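\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Col}{\mathrm{Col}}

\title{Planet-crossing orbits in the planar three body problem: perpetual stability, density of collisions and final motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

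\begin{abstract}
Consider a massless body moving in the plane under the attraction of the Sun and of a planet of mass $\mu$ on a circular orbit. We prove that, among the orbits which cross the path of the planet, a proportion bounded below by an absolute constant is stable for all time, however small $\mu$ is. Hence, for small $\mu$, the closure of the collision orbits misses a fixed proportion of any given bounded open set. This answers in the negative the question of Siegel and Alekseev on the density of collisions, in the form given to it by Guardia, Kaloshin and Zhang. We also determine the exponent of asymptotic density: in the crossing region, collision orbits are $\mu^{1/2}|\log\mu|^2$-dense and leave holes of radius $c\mu^{1/2}$. The density estimate holds for the full planar three body problem with two planets of arbitrary mass ratio. On explicit open sets it also holds for the orbits that eject a planet and, in the restricted problem, for each of Chazy's final motions. The proofs combine a normal form that is uniform over resonances of order up to $\mu^{-1/3}$, Diophantine estimates, Moser's twist theorem and a shooting argument.
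\end{abstract}

\tableofcontents

\section{Introduction}

Collisions in the three body problem are exceptional from the point of view of measure \cite{Saari}. Whether they are also exceptional from the point of view of topology is an old problem. It goes back to Siegel \cite{Siegel} and was posed by Alekseev \cite{Alekseev}, who asked whether collision orbits can be dense in an open subset of the phase space.

The natural place to look for such a set is the region where two small bodies revolve around the Sun on crossing ellipses. If their masses vanish, collision orbits are indeed dense there. If the masses are small and positive, this is the region of Poincar\'e's second-species solutions \cite{Poincare}, and of the chaotic and oscillatory motions constructed by Guardia, Lamas and Seara \cite{GLS25}. For the Restricted Planar Circular Three Body Problem (RPC3BP) with mass ratio $\mu$, Guardia, Kaloshin and Zhang state the problem as follows.

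\begin{question}[Siegel, Alekseev; see {\cite[\S1.4]{GKZ}}]\label{q:siegel}
Does the phase space of the RPC3BP contain a non-empty open set, independent of $\mu$, in which collision orbits are dense?
\end{question}

As a step towards a positive answer, they prove that collision orbits are $O(\mu^{1/20})$-dense in the crossing region.

We show that the answer is negative, and that the obstruction does not fade as $\mu\to0$: a fixed proportion of the crossing orbits avoids Jupiter forever. We then find how dense collisions really are, and we prove that Chazy's final motions \cite{Chazy} are just as dense. Recall that a solution of the RPC3BP defined for all $t\ge0$ is \emph{hyperbolic} ($\mathcal H^+$) or \emph{parabolic} ($\mathcal P^+$) if the massless body tends to infinity with, respectively, positive or zero limit speed relative to the center of mass. It is \emph{bounded} ($\mathcal B^+$) if the body stays in a bounded region, and \emph{oscillatory} ($\mathcal{OS}^+$) if its distance to the Sun is unbounded but does not tend to infinity.

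\subsection{Main results}

Let the Sun have mass $1-\mu$ and let two planets have masses $\mu m_1,\mu m_2$, where $m_1\ge0$, $m_2>0$ and $m_1+m_2=1$. Their positions $X_1,X_2\in\mathbb C$ relative to the Sun satisfy
\begin{equation}\label{eq:3bp}
\ddot X_i=-(1-\mu m_j)\frac{X_i}{|X_i|^3}+\mu m_j\left(\frac{X_j-X_i}{|X_j-X_i|^3}-\frac{X_j}{|X_j|^3}\right),\qquad\{i,j\}=\{1,2\}.
\end{equation}
By Kepler motion and osculating orbits we always mean those of \eqref{eq:3bp} with $\mu=0$. We write $X\wedge Y=\im(\overline XY)$ and $X\cdot Y=\re(\overline XY)$.

The RPC3BP is the case $m_1=0$, $X_2=e^{it}$, in which the two planets are called the Asteroid and Jupiter. In the rotating variables $(Z,\Pi)=e^{-it}(X_1,\dot X_1)\in\R^4$ it has the Hamiltonian
\begin{equation}\label{eq:H}
H_\mu=\frac{|\Pi|^2}2-Z\wedge\Pi-\frac1{|Z|}-\mu W(Z),\qquad W(Z)=\frac1{|Z-1|}-\frac1{|Z|}-\re Z.
\end{equation}
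The barycentric variables of \cite{GKZ,GLS25} differ from these by a translation of size $O(\mu)$, which affects none of the statements below. Let $a$ and $e$ be the osculating semimajor axis and eccentricity of the Asteroid. The \emph{crossing region} is
\[
\mathcal V=\{(Z,\Pi):\ 0<e<1,\ \ a(1-e)<1<a(1+e)\}.
\]
We denote by $\Col_\mu$ the set of initial conditions that collide with the Sun or with Jupiter, in the future or in the past.

The first main result concerns stability.

\begin{theorem}\label{thm:stable}
There is an absolute constant $c_*\in(0,1/2)$ with the following property. For every non-empty bounded open set $\mathcal U\subset\mathcal V$ there exist $C,\mu_0>0$ such that, for $0<\mu<\mu_0$, there is an open set $\mathcal U_\mu\subset\mathcal U$ with
\[
\vol(\mathcal U_\mu)\ge c_*\vol(\mathcal U)
\]
whose orbits under \eqref{eq:H} are defined for all $t\in\R$ and satisfy
\[
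|Z(t)-1|\ge C^{-1}\mu^{1/3},\qquad |a(t)-a(0)|+|e(t)-e(0)|\le C\mu^{2/3}.
\]
\end{theorem}

For comparison, when $\mu=0$ almost every orbit in $\mathcal V$ passes arbitrarily close to Jupiter. Theorem \ref{thm:stable} leads to the answer to Question \ref{q:siegel} in the whole phase space.

\begin{theorem}\label{thm:siegel}
For every non-empty bounded open set $\mathcal U\subset\R^4$ there exists $\mu_0>0$ such that
\[
\vol\left(\mathcal U\setminus\overline{\Col_\mu}\right)\ge c_*\vol(\mathcal U)\qquad\text{for all }0<\mu<\mu_0.
\]
In particular, collision orbits are not dense in $\mathcal U$ for any of these values of $\mu$.
\end{theorem}

The second main result goes in the opposite direction, and it holds for the full problem. Let $\mathcal C\subset\R^8$ be the open set of states whose two osculating orbits are non-degenerate ellipses (circles are allowed) that cross transversally. Two distinct conics with a focus at the Sun meet at most twice, because on each of them $1/|X|$ is a trigonometric polynomial of degree one in the polar angle. So there are exactly two crossing points. At a crossing point $X$, let $V_1,V_2$ be the two Kepler velocities and set $V=m_1V_1+m_2V_2$, $v=|V_1-V_2|$. Let $\mathcal E\subset\mathcal C$ be the open set where, at both crossing points,
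\begin{equation}\label{eq:E}
|V|+m_2v>\sqrt{2/|X|},\qquad X\wedge V\ne0,\qquad |V|\ne m_1v.
\end{equation}
Since $|V|+m_2v>|V_1|$, the first condition holds when the orbit of planet 1 is close enough to a crossing parabola. The other two hold generically. Thus $\mathcal E\neq\emptyset$ for all $m_1,m_2$.

\begin{theorem}\label{thm:dense}
Fix $m_1,m_2$ and a compact set $K\subset\mathcal C$. There exists $\mu_0>0$ such that, for $0<\mu<\mu_0$ and every $z\in K$, the ball with center $z$ and radius $\mu^{1/2}|\log\mu|^2$ contains:
\begin{enumerate}
\item an initial condition of \eqref{eq:3bp} for which the two planets collide at a time $t\in(0,\mu^{-1/2})$;
\item if $K\subset\mathcal E$, an initial condition near which all solutions are defined for every $t\ge0$, keep $X_2$ bounded, and satisfy $\lim_{t\to+\infty}|X_1(t)|/t>0$.
\end{enumerate}
Both can be obtained from $z$ by changing only the position and velocity of planet 1.
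\end{theorem}

By its last sentence, the theorem also applies to the circular and elliptic restricted problems. In the circular case, \eqref{eq:E} reduces to $H_0>-\sqrt2$. The next theorem shows that the exponent $1/2$ is then optimal, and that it is shared by the final motions.

\begin{theorem}\label{thm:final}
The following statements hold for the RPC3BP.
\begin{enumerate}
\item For every non-empty open set $\mathcal U\subset\mathcal V$ there exist $c,\mu_0>0$ such that, for $0<\mu<\mu_0$, $\mathcal U$ contains a ball of radius $c\mu^{1/2}$ whose orbits are all bounded and collision-free.
\item For every compact set $K\subset\mathcal V\cap\{H_0>-\sqrt2\}$ there exists $\mu_0>0$ such that, for $0<\mu<\mu_0$, every ball of radius $\mu^{1/2}|\log\mu|^2$ centered in $K$ meets each of the sets $\mathcal H^+$, $\mathcal P^+$, $\mathcal B^+$ and $\mathcal{OS}^+$.
\end{enumerate}
\end{theorem}

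\begin{remark}
Theorem \ref{thm:siegel} does not exclude that, for a given $\mu$, collisions are dense in a small open set which depends on $\mu$. That version of Alekseev's question remains open. Item 2 of Theorem \ref{thm:dense} limits the size of such a set, also in the full problem: forward collisions are not dense in any ball of radius $\mu^{1/2}|\log\mu|^2$ centered in $K\subset\mathcal E$.
\end{remark}

Theorems \ref{thm:stable} and \ref{thm:siegel} are proved in Section \ref{sec:proofstable}, and Theorems \ref{thm:dense} and \ref{thm:final} in Section \ref{sec:proofdense}.

\subsection{Literature and previous results}

The work closest to ours is \cite{GKZ}. It treats the RPC3BP in the same region $\mathcal V$, and its authors note that their exponent $1/20$ can be raised to any number below $1/17$. They cut off the singularity and follow KAM tori of the modified system up to an encounter. Our density proof uses no invariant tori, which is why it extends to the full problem. Collision orbits are also known to accumulate on the punctured tori of \cite{CL,Fejoz}. For a recent mention of Alekseev's question as an open problem, see \cite{Paradela}. Item 2 of Theorem \ref{thm:dense} is an asymptotic statement in the direction of Herman's question \cite{Herman} on whether bounded motions are nowhere dense.

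Second-species orbits were constructed in \cite{MN,BM,FNS} for the restricted problem and in \cite{BN} for the full one. Their relation to final motions is the subject of \cite{GLS25}; see also \cite{GLS24} for passages close to the Sun and \cite{Pasiut} for the Earth--Moon mass ratio. The orbits of \cite{GLS25} have prescribed past and future behavior and accumulate on collision. Theorem \ref{thm:final} prescribes only the future, but it does so near every point of an open set which is independent of $\mu$.

That a mean motion resonance can protect a crossing orbit is well known in astronomy, Pluto being the standard example \cite{CH}. Islands of individual resonances at high eccentricity are studied, for instance, in \cite{PS,WM}. One such island is enough to make a hole in $\overline{\Col_\mu}$, but its measure tends to zero with $\mu$. The content of Theorem \ref{thm:stable} is the uniformity in $\mu$, which requires resonances of unbounded order. The idea that many small islands can add up to a measure independent of the small parameter is due to Neishtadt, Sidorenko and Treschev \cite{NST} (see also \cite{NSTV}), in the different setting of slow separatrix crossings.

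\subsection{Main ideas for the proofs}

\begin{enumerate}
\item During one revolution, Jupiter changes the angular momentum of the Asteroid by $\mu$ times the derivative of a potential with two logarithmic singularities. The main part of this kick is a sum of two cotangents (Section \ref{sec:kepler}).

\item At a resonance $p/q$ we add $q$ consecutive kicks. A sum of cotangents over equally spaced points is again a cotangent. After rescaling, every resonance is therefore described by the same family of nonlinear oscillators, with a time step $\eps\asymp\sqrt{\mu q^3}$. Moser's theorem gives a chain of islands of area $\asymp\eps/q^2$. There are $\asymp Q^2$ fractions with $q\asymp Q$. Choosing $Q\asymp\mu^{-1/3}$, so that $\eps$ is a small constant, gives a total area independent of $\mu$.

\item Partial sums of the kicks can exceed the complete sum by a factor $\log q$, which would destroy the uniformity. A Diophantine condition on the inverse of $p$ modulo $q$ removes this factor, and it holds for most fractions (Section \ref{sec:islands}).

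\item For the density results, we view the Kepler motion as a straight line in the plane of the two mean longitudes, where collisions form a periodic array of punctures. A descent argument gives a segment that ends at a puncture and is the diagonal of a puncture-free rhombus of angle $\asymp\alpha$. The total impulse received along it is $O(\mu|\log\mu|/\alpha)$. This is much less than $\alpha$ when $\alpha^2\gg\mu|\log\mu|$, and then a shooting argument in the style of Wa\.zewski \cite{Waz} reaches the encounter (Section \ref{sec:aim}).

\item At the encounter we use Rutherford's deflection law (Section \ref{sec:flyby}). As in \cite{GKZ}, the collision itself comes from a connectedness argument. The final motions come from nested intervals and from the classical winding of nearly parabolic orbits \cite{Moser73}.
\end{enumerate}

Throughout, $A$ denotes absolute constants. The constants $C,c>0$, and those in $O(\cdot)$ and $\asymp$, may depend on the compact sets under consideration, but not on $\mu,p,q$. The symbol $o(\cdot)$ refers to $\mu\to0$ and is uniform on these compact sets.

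\section{The Kepler problem and the perihelion map}\label{sec:kepler}

We use the Delaunay variables $(\ell,g,L,G)$ for \eqref{eq:H}. Here $\ell$ is the mean anomaly, $g$ is the polar angle of the perihelion in the rotating frame, $L=\sqrt a$, and $G$ is the angular momentum. They are symplectic, and $H_0=-1/(2L^2)-G$. On the level $H_0=h$ we put
\[
L_0(G)=(-2(h+G))^{-1/2},\qquad\omega(G)=L_0^3,\qquad\omega'(G)=3L_0^5>0.
\]
The dependence on $h$ is omitted from the notation. We fix a compact set $\mathcal R$ of pairs $(h,G)$ corresponding to orbits in $\mathcal V$.

The Kepler orbit that starts at perihelion is $(\ell,g-\omega\ell,L_0,G)$, with $t=\omega\ell$. Let $Z_0(\ell;g,G)$ be its position. It crosses the unit circle at two values $\ell_\pm(G)\in(0,2\pi)$, and it meets Jupiter at $\ell_\pm$ for exactly one value $g_\pm(G)\in\T=\R/2\pi\Z$ of $g$. Set
\[
d(g,G)=\min_\pm\dist(g,g_\pm(G)).
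\]
At such a meeting the velocity relative to Jupiter has a non-zero radial component, tangential component $G-1$ and modulus $v=\sqrt{2h+3}$. With $\tau=\omega(\ell-\ell_\pm)$ and $\gamma=g-g_\pm$, this gives
\begin{equation}\label{eq:quad}
|Z_0-1|^2=\mathcal N(\tau,\gamma)+O\big((|\tau|+|\gamma|)^3\big),\qquad\mathcal N=v^2\tau^2+2(G-1)\tau\gamma+\gamma^2,
\end{equation}
and $\mathcal N$ is positive definite. For $d>0$ we define
\[
M(g,G)=\omega(G)\int_0^{2\pi}W(Z_0(\ell;g,G))\,d\ell.
\]

Let $F$ be the return map to the section $\{\ell=0,\ H_\mu=h\}$, in the coordinates $(g,G)$. The next two lemmas are proved in Appendix \ref{app:map}.

\begin{lemma}\label{lem:map}
There are $C,c>0$ with the following property. Let $(g_*,G_*)$ be real, with $(h,G_*)\in\mathcal R$ and $d=d(g_*,G_*)\ge C\sqrt\mu$. Then $F$ is defined, holomorphic and area-preserving on the polydisc $|g-g_*|,|G-G_*|<cd$, where
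\[
F(g,G)=\Big(g-2\pi\omega(G)+O(\mu d^{-1}),\ \ G+\mu\,\partial_gM(g,G)+O(\mu^2d^{-3})\Big)
\]
and $\partial_G\partial_gM=O(d^{-2})$. During the revolution, real orbits satisfy $|Z-1|\ge cd$, and $L,G$ vary by $O(\mu d^{-1})$.
\end{lemma}

\begin{lemma}\label{lem:cot}
For $(h,G)\in\mathcal R$,
\[
\partial_gM(g,G)=-\frac1v\sum_\pm\cot\frac{g-g_\pm}2+B(g,G),\qquad\int_\T B(g,G)\,dg=0.
\]
On the complex disc $|g-g_*|<cd$, where $g_*$ is real and $d=d(g_*,G)>0$, one has $|B|\le Cd^{-3/4}$ and $|\partial_gB|\le Cd^{-7/4}$.
\end{lemma}

We also need the standard fact that hyperbolic escape is robust. We state it for the general system \eqref{eq:3bp}.

\begin{lemma}\label{lem:escape}
Suppose that, in the Kepler motion starting at $z_0$, planet 2 describes a non-degenerate ellipse, planet 1 has positive energy, and there is no collision for $t\ge0$. Then, for $(z,\mu)$ close to $(z_0,0)$, the solution starting at $z$ is defined for all $t\ge0$, $X_2$ is bounded, and $|X_1(t)|/t$ has a positive limit.
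\end{lemma}

\begin{proof}
Let $Y$ be the position of planet 1 relative to the center of mass of the other two bodies. While $X_2$ is bounded and $|Y|$ is large,
\[
|\ddot Y|\le2|Y|^{-2},\qquad\ddot X_2=-(1-\mu m_1)X_2|X_2|^{-3}+O(\mu|Y|^{-2}).
\]
Let $w\ne0$ be the limit velocity of planet 1 in the Kepler motion. Fix a large time $T$. For $(z,\mu)$ close to $(z_0,0)$, the solution exists on $[0,T]$, and $Y(T)/T$ and $\dot Y(T)$ are within $|w|/4$ of $w$. As long as $|\dot Y-w|\le|w|/2$ we have $|Y|\ge|w|t/2$. Hence $\dot Y$ varies by $O(1/T)$, and the elements of the ellipse of $X_2$, computed with central mass $1-\mu m_1$, vary by $O(\mu)$. These conditions therefore persist for all $t\ge T$, and $\dot Y$ has a non-zero limit.
\end{proof}

\section{Stability islands at resonances of high order}\label{sec:islands}

\subsection{Good fractions}

We write $\|\cdot\|$ for the distance to the nearest integer.

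\begin{definition}
Let $p/q$ be a reduced fraction with $q\ge2$, and let $\bar p$ be the inverse of $p$ modulo $q$. We call $p/q$ \emph{good} if $\|k\bar p/q\|\ge1/(100k^2)$ for $1\le k<q$.
\end{definition}

The following lemmas are proved in Appendix \ref{app:arith}. The first says that good fractions are abundant, and the second controls partial sums along them.

\begin{lemma}\label{lem:count}
Let $J$ be a bounded interval. For $Q$ large enough, depending only on upper and lower bounds for $|J|$, there are at least $\frac12|J|Q^2$ good fractions $p/q\in J$ with $Q\le q\le2Q$.
\end{lemma}

\begin{lemma}\label{lem:sums}
Let $p/q$ be good, let $d(g)$ be the distance from $g$ to two given points of $\T$, and suppose that the points $g_j=g_0-2\pi jp/q$ satisfy $d(g_j)\ge1/q$. Let $\theta\in\{3/4,1\}$, and let $\phi$ be a complex-valued $C^1$ function on $\{d\ge1/q\}$ with $|\phi|\le d^{-\theta}$ and $|\phi'|\le d^{-1-\theta}$. Then
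\[
\Big|\sum_{j=0}^{n-1}\phi(g_j)-\frac nq\sum_{j=0}^{q-1}\phi(g_j)\Big|\le Aq^\theta,\qquad0\le n\le q.
\]
\end{lemma}

\subsection{The islands}

We use Moser's theorem in its version for small twist.

\begin{theorem}[Moser \cite{Moser62}]\label{thm:moser}
There is an integer $k$ with the following property. Given $I_1<I_2$ and $c_0>1$, there exists $\delta>0$ such that, for every $\eps\in(0,1]$, a map
\[
(\vartheta,I)\mapsto\big(\vartheta+\eps\,\Omega(I)+\eps\,\phi_1(\vartheta,I),\ I+\eps\,\phi_2(\vartheta,I)\big),\qquad(\vartheta,I)\in\T\times[I_1,I_2],
\]
has an invariant curve which is a graph over $\T$, provided that $\Omega'\ge1/c_0$, $\|\Omega\|_{C^k}\le c_0$, $\|\phi_1\|_{C^k}+\|\phi_2\|_{C^k}\le\delta$, and every closed curve which is a graph over $\T$ meets its image.
\end{theorem}

Let $(h,G_0)\in\mathcal R$ satisfy $\omega(G_0)=p/q$. Evaluating $\omega'$ and $g_\pm$ at $G_0$, we set
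\begin{equation}\label{eq:eps}
\eps=\left(\frac{4\pi\omega'\mu q^3}{v}\right)^{1/2},\qquad\sigma=\frac{\eps}{2\pi\omega'q^2},\qquad\text{so that}\quad\frac{\mu}{\sigma v}=\frac{\eps}{2q}.
\end{equation}
We call an angle $g_0$ \emph{admissible} if
\[
q(g_\pm-g_0)\equiv\pm b\pmod{2\pi}\qquad\text{for some $b$ with }\cos b<1/4.
\]
At least one of the angles $(g_++g_-)/2$ and $(g_++g_-)/2+\pi/q$ is admissible, since they give opposite values of $\cos b$. Admissibility is preserved by adding multiples of $2\pi/q$.

\begin{proposition}\label{prop:island}
There are absolute constants $\eps_0,r_0\in(0,1/4)$, and constants $q_0,C$ depending on $\mathcal R$, with the following property. If $p/q$ is good, $q\ge q_0$, $0<\eps\le\eps_0$ and $g_0$ is admissible, then every orbit that starts on the section in the ellipse
\begin{equation}\label{eq:ellipse}
q^2(g-g_0)^2+\sigma^{-2}(G-G_0)^2<r_0^2
\end{equation}
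is defined for all $t\in\R$ and satisfies
\[
|Z-1|\ge1/(Cq),\qquad|G-G_0|+|L-L_0(G_0)|\le Cq^{-2}.
\]
\end{proposition}

\begin{proof}
Put $g_j=g_0-2\pi jp/q$ and $d_j=d(g_j,G_0)$. Since $q(g_j-g_\pm)\equiv\mp b$ and $\arccos(1/4)>1$, we have $d_j\ge1/q$. The points $g_0,\dots,g_{q-1}$ are equally spaced on $\T$, so
\begin{equation}\label{eq:dsum}
\sum_{j<q}d_j^{-1}\le Aq\log q,\qquad\sum_{j<q}d_j^{-\theta}\le Aq^\theta\quad(\theta\ge7/4).
\end{equation}

\medskip\noindent\textbf{Step 1. A model with absolute constants.}
For complex $|x|\le1/2$, define
\[
f_j(x)=\frac1{2q}\sum_\pm\cot\frac{g_j+x/q-g_\pm}2,\qquad U_b(x)=-\log(\cos x-\cos b).
\]
The identity $\sum_{j<q}\cot(t-\pi jp/q)=q\cot(qt)$ gives
\begin{equation}\label{eq:full}
\sum_{j<q}f_j(x)=\frac12\cot\frac{x-b}2+\frac12\cot\frac{x+b}2=-U_b'(x).
\end{equation}
We have $|f_j'|\le A(qd_j)^{-2}$. Using \eqref{eq:dsum}, and then \eqref{eq:full} with Lemma \ref{lem:sums} for $\theta=1$, we obtain
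\begin{equation}\label{eq:fbounds}
\sum_{j<q}\sup|f_j'|\le A,\qquad\max_{n\le q}\,\sup\Big|\sum_{j<n}f_j\Big|\le A.
\end{equation}
Consider the recurrence
\begin{equation}\label{eq:model}
x_{j+1}=x_j+\frac\eps q\,y_j,\qquad y_{j+1}=y_j+\eps f_j(x_j),\qquad0\le j<q,
\end{equation}
with complex data $|x_0|,|y_0|\le1/4$. If $\eps_0$ is small, induction on $n$ and \eqref{eq:fbounds} give
\[
|x_n-x_0|\le\eps,\qquad\Big|y_n-y_0-\eps\sum_{j<n}f_j(x_0)\Big|\le A\eps^2,\qquad|y_n-y_0|\le A\eps.
\]
So the map $\Phi_0:(x_0,y_0)\mapsto(x_q,y_q)$ differs from $(x+\eps y,\,y-\eps U_b'(x))$ by at most $A\eps^2$. Let $\varphi^t$ be the flow of $\dot x=y$, $\dot y=-U_b'(x)$. By Cauchy's estimates, on the real square $S=[-1/8,1/8]^2$,
\begin{equation}\label{eq:modelflow}
\|\Phi_0-\varphi^\eps\|_{C^k(S)}\le A\eps^2.
\end{equation}

\medskip\noindent\textbf{Step 2. Comparison with the true map.}
Write the $j$-th iterate under $F$ as $(g_j+x_j/q,\,G_0-\sigma y_j)$. Suppose that
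\begin{equation}\label{eq:domain}
|x_j|,|y_j|\le1/2,\qquad|\im x_j|\le c_1.
\end{equation}
At the real point $(g_j+\re x_j/q,G_0)$ we have $d\ge d_j/2$. Moreover $\sigma\le C\eps q^{-2}$ and $\mu\le C\eps^2q^{-3}$. Hence Lemmas \ref{lem:map} and \ref{lem:cot} apply if $c_1=c_1(\mathcal R)$ is small and $q_0$ is large. By \eqref{eq:eps}, the iterates satisfy \eqref{eq:model} with error terms $\alpha_j$ and $\beta_j$ added to the first and second equation, where
\begin{align*}
\alpha_j&=O\big(q\sigma^2+q\mu d_j^{-1}\big),\\
\beta_j&=-\frac{\eps v}{2q}B(g_j,G_0)+\frac\eps q\,O\big(q^{-1}d_j^{-7/4}+\sigma d_j^{-2}+\mu d_j^{-3}\big).
\end{align*}
The last three terms come, in this order, from freezing $x$ in $B$, from freezing $G$ in $\partial_gM$, and from the remainder in Lemma \ref{lem:map}.

Compare $\sum_{j<q}B(g_j,G_0)$ with $\frac q{2\pi}\int_\T B=0$, using the arcs of length $2\pi/q$ centered at the $g_j$. The boundedly many arcs within $2\pi/q$ of $g_\pm$ contribute $O(q^{3/4})$ to both quantities. On each of the others the difference is $O(q^{-1}d_j^{-7/4})$. So the complete sum is $O(q^{3/4})$. By Lemma \ref{lem:sums} with $\theta=3/4$, all partial sums are $O(q^{3/4})$ as well. Together with \eqref{eq:dsum}, this gives
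\[
\Big|\sum_{j<n}\alpha_j\Big|+\Big|\sum_{j<n}\beta_j\Big|\le C\eps q^{-1/4}
\]
whenever $n\le q$ and \eqref{eq:domain} holds for $j<n$.

Take complex initial data within $c_1/8$ of $S$. By \eqref{eq:fbounds}, the Lipschitz constants of the increments in \eqref{eq:model} add up to at most $A\eps$. We apply the discrete Gronwall inequality twice. First, the model orbit stays within $c_1/4$ of a real model orbit. Second, the true orbit stays within $C\eps q^{-1/4}$ of the model orbit. For $q_0$ large, this proves \eqref{eq:domain} for all $j\le q$ by induction.

Since $g_q=g_0$ in $\T$, the true map $\Phi:(x_0,y_0)\mapsto(x_q,y_q)$ is $F^q$ in affine coordinates, and it preserves area. By Cauchy's estimates and \eqref{eq:modelflow},
\begin{equation}\label{eq:trueflow}
\|\Phi-\varphi^\eps\|_{C^k(S)}\le\eps\big(A\eps+Cq^{-1/4}\big).
\end{equation}

\medskip\noindent\textbf{Step 3. An invariant curve.}
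Let $s=(1-\cos b)^{-1}\in[1/2,4/3]$. Then
\[
U_b(x)=U_b(0)+\frac s2x^2+\frac{s(3s-1)}{24}x^4+O(x^6).
\]
In action-angle variables $(\vartheta,I)$ for $y^2/2+U_b(x)$ around the origin, the frequency is therefore
\[
\Omega_b(I)=\sqrt s+\frac{3s-1}8I+O(I^2).
\]
These objects depend smoothly on $\cos b\in[-1,1/4]$, and $(3s-1)/8\ge1/16$. So there is an absolute $I_1>0$ such that the annulus $I_1\le I\le2I_1$ lies in the interior of $S$ and $\Omega_b'\ge1/32$ on it.

The map $\Phi$ is an area-preserving embedding of $S$, close to the identity. A graph in the annulus and its image bound two discs of equal area which both contain the origin, so the two curves meet. By \eqref{eq:trueflow}, Theorem \ref{thm:moser} applies if $\eps_0$ is a small absolute constant and $q_0$ is large.

The disc bounded by the invariant curve is mapped onto itself by $\Phi$. It contains $\{x^2+y^2<r_0^2\}$ for an absolute $r_0$. The estimates along the orbits follow from \eqref{eq:domain} and the last statement of Lemma \ref{lem:map}.
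\end{proof}

\section{Proof of Theorems \ref{thm:stable} and \ref{thm:siegel}}\label{sec:proofstable}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\Psi_\mu(t,h,g,G)$ be the time-$t$ image of the point $(g,G)$ of the section $\{\ell=0,H_\mu=h\}$. These are flow-box coordinates, in which the volume is $dt\,dh\,dg\,dG$. The map $\Psi_0$ is a diffeomorphism from $\{0<t<2\pi\omega,\ d>0\}$ onto an open subset of full measure of $\mathcal V$, and $\Psi_\mu\to\Psi_0$ in $C^1$ on compact subsets.

Choose finitely many disjoint closed boxes $J_t\times J_h\times J_g\times J_G$ in $\Psi_0^{-1}(\mathcal U)$, of total volume at least $\vol(\mathcal U)/2$. Take them so small that $\omega'$ and $\omega'/v$ vary by a factor at most $2$ on each. For small $\mu$, the map $\Psi_\mu$ embeds their union in $\mathcal U$. It is enough to find an absolute proportion of stable points in each box.

Fix a box and let $\omega'_{\min}$ be the minimum of $\omega'$ on it. Define $Q\asymp\mu^{-1/3}$ by
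\[
4\pi\mu(2Q)^3\max(\omega'/v)=\eps_0^2.
\]
For $Q\le q\le2Q$ we have $\eps_0/4\le\eps\le\eps_0$, and hence $\sigma\ge\eps_0/(64\pi\omega'_{\min}Q^2)$. Consider all the ellipses \eqref{eq:ellipse} with $p/q$ good, $Q\le q\le2Q$, $(h,G_0)$ interior to $J_h\times J_G$, and $g_0$ admissible. Their union is open in the variables $(h,g,G)$, because $G_0,g_0,\sigma$ can be continued in $h$ and the condition $\cos b<1/4$ is open. By Proposition \ref{prop:island}, its orbits satisfy the estimates of the theorem.

It remains to bound the area of this union for fixed $h$. Let $J$ be the middle half of $\omega(J_G)$. By Lemma \ref{lem:count}, $J$ contains at least $\frac14\omega'_{\min}|J_G|Q^2$ good fractions with $Q\le q\le 2Q$. For small $\mu$, each of them gives at least $q|J_g|/(4\pi)$ disjoint ellipses inside $J_g\times J_G$, each of area $\pi r_0^2\sigma/q$. On these ellipses
\[
|\omega(G)-p/q|\le\frac{\eps_0}{\pi Q^2}<\frac1{8Q^2},
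\]
whereas distinct fractions are at least $1/(4Q^2)$ apart. So ellipses of distinct fractions are disjoint. Their total area is at least
\[
\frac{\omega'_{\min}|J_G|Q^2}4\cdot\frac{r_0^2|J_g|}4\cdot\frac{\eps_0}{64\pi\omega'_{\min}Q^2}=\frac{r_0^2\eps_0}{1024\pi}|J_g||J_G|.
\]
Integration in $t$ and $h$ proves the theorem with $c_*=r_0^2\eps_0/(2048\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:siegel}]
Up to a null set, $\R^4$ is the disjoint union of $\mathcal V$ and two other sets. The set $\mathcal V'$ consists of the ellipses with $0<e<1$ that do not meet the unit circle. The set $\mathcal V''$ consists of the hyperbolic Kepler motions that never meet the Sun or Jupiter.

Every point of $\mathcal V'\cup\mathcal V''$ has a neighborhood which is disjoint from $\Col_\mu$ for all small $\mu$. For $\mathcal V''$ this is Lemma \ref{lem:escape}, applied in both directions of time. In $\mathcal V'$, the map $F$ is exact symplectic on whole annuli $\T\times J_G$, and it is $O(\mu)$-close in $C^k$ to $(g-2\pi\omega(G),G)$, locally uniformly in $h$. Theorem \ref{thm:moser} with $\eps=1$ gives invariant curves above and below the point, and these confine the nearby orbits.

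Choose a compact subset of $\mathcal U\cap(\mathcal V'\cup\mathcal V'')$ with at least half of its volume. For small $\mu$ it is disjoint from $\overline{\Col_\mu}$. If $\mathcal U\cap\mathcal V\neq\emptyset$, apply Theorem \ref{thm:stable} to it. Adding the two volumes completes the proof.
\end{proof}

\section{Reaching a close encounter}\label{sec:aim}

We now turn to the general system \eqref{eq:3bp}, and we write $\Delta=X_1-X_2$. On $\mathcal C$ we use the analytic coordinates $(I,\lambda)$. Here $I\in\R^6$ collects the semimajor axes $a_i$ and the eccentricity vectors, and $\lambda\in\T^2$ the mean longitudes, counted in the direction of motion. The Kepler motion is $\dot I=0$, $\dot\lambda=n(I)$, with $n_i=a_i^{-3/2}$. We write $\omega=n_2/n_1$ and lift $\lambda$ to $\R^2$. By covering $K$ with finitely many pieces, we may assume that $I$ ranges over a small ball.

For given $I$, the equation $\Delta=0$ has the solutions $\lambda^\pm(I)+2\pi\Z^2$, which we call \emph{punctures}. They depend analytically on $I$, and their mutual distances are bounded below. Since the ellipses cross transversally,
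\begin{equation}\label{eq:dist}
|\Delta|\ge c\,\dist\big(\lambda,\{\text{punctures}\}\big).
\end{equation}
Equation \eqref{eq:3bp} gives
\begin{equation}\label{eq:pert}
|\dot I|+|\dot\lambda-n(I)|\le C\mu|\Delta|^{-2}.
\end{equation}

\subsection{An unobstructed Kepler collision}

\begin{lemma}\label{lem:shot}
For every large $T$ there are $c,C>0$ with the following property. For all small $\alpha>0$ and all $z\in K$ there exist a state $(I_*,\lambda_*)$ and a number $N\in[T-1,8/\alpha]$ such that:
\begin{enumerate}
\item $(I_*,\lambda_*)$ is within $C\alpha|\log\alpha|$ of $z$, and differs from it only in the data of planet 1;
\item the line $\lambda_*+s(1,\omega(I_*))$ passes through a puncture at $s=N$;
\item the distance $D(s)$ from the point $s$ of this line to the punctures satisfies
\begin{equation}\label{eq:D}
D(s)\ge c\,\alpha\,w(s)\quad\text{for }0\le s\le N-\alpha,\qquad w(s):=1+\min(s,N-s).
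\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=(I_0,\lambda_0)$, $\omega_0=\omega(I_0)$ and $\bar\nu=4\alpha|\log\alpha|$. For $|\nu|\le\bar\nu$, let $I(\nu)$ be obtained from $I_0$ by changing $a_1$ so that $\omega=\omega_0+\nu$. Given a starting point $\lambda_*$ and a puncture $P=(P_1,P_2)$, set
\[
s_P=P_1(I_0)-\lambda_{*1},\qquad y_P(\nu)=(\omega_0+\nu)\big(P_1(I(\nu))-\lambda_{*1}\big)-\big(P_2(I(\nu))-\lambda_{*2}\big).
\]
Thus $y_P(\nu)$ is the amount by which the line misses $P$. We have $y_P'=s_P+O(1)$. We take $T\geq 8$ so large that $y_P'\ge s_P/2$ whenever $s_P\ge T$.

First we choose $\lambda_*=\lambda_0+(\xi,0)$, with $|\xi|\le C\bar\nu$, such that
\begin{equation}\label{eq:start}
|y_P(\nu)|\ge\bar\nu\qquad\text{whenever }|s_P|\le T,\ |\nu|\le\bar\nu.
\end{equation}
This is possible because only boundedly many punctures can violate \eqref{eq:start}, and each of them excludes an interval of values of $\xi$ of length $O(\bar\nu)$.

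Next we choose the target. There is a puncture $P^0$ with $s_0:=s_{P^0}\in[7/\alpha,7/\alpha+2\pi]$ and $|y_{P^0}(0)|\le\pi$. Then $y_{P^0}$ has a zero $\nu_0$ with $|\nu_0|\le\alpha$. Suppose that $P^k$, $s_k=s_{P^k}$ and a zero $\nu_k$ of $y_{P^k}$ are given. If some puncture $P$ satisfies
\begin{equation}\label{eq:obstruct}
T\le s_P<s_k,\qquad|y_P(\nu_k)|<\alpha\min(s_P,\,s_k-s_P),
\end{equation}
we take it as $P^{k+1}$. The zero $\nu_{k+1}$ of $y_{P^{k+1}}$ then satisfies
\[
|\nu_{k+1}-\nu_k|\le2\alpha\min\Big(1,\frac{s_k}{s_{k+1}}-1\Big)\le3\alpha\log\frac{s_k}{s_{k+1}}.
\]
These bounds telescope to $|\nu_{k+1}|\le\alpha+3\alpha\log(s_0/T)<\bar\nu$, so all the zeros exist in the allowed interval. The $s_k$ decrease strictly within a finite set. Hence the process stops, at a puncture $P^*$ and a parameter $\nu_*$ for which \eqref{eq:obstruct} has no solution.

Put $I_*=I(\nu_*)$, $\tilde s_P=P_1(I_*)-\lambda_{*1}=s_P+O(\bar\nu)$ and $N=\tilde s_{P^*}$. Items 1 and 2 are clear. The distance from the point $s$ of the line to a puncture $P$ is at least $c\,(|s-\tilde s_P|+|y_P(\nu_*)|)$. Since the punctures are separated, there is $c_0>0$ such that $|y_P(\nu_*)|\ge c_0$ if $P\ne P^*$ and $|s_P-s_{P^*}|\le c_0$. For $0\le s\le N-\alpha$ we distinguish three cases.
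\begin{itemize}
\item If $P=P^*$, then $|s-\tilde s_P|=N-s\ge\alpha w(s)/2$.
\item If $s_P<-T$ or $s_P>s_{P^*}+c_0$, then $|s-\tilde s_P|\ge c\,w(s)$.
\item Otherwise $|y_P(\nu_*)|\ge c\,\alpha\,w(\tilde s_P)$, by \eqref{eq:start}, by the failure of \eqref{eq:obstruct}, or by the choice of $c_0$.
\end{itemize}
Since $w$ is $1$-Lipschitz, \eqref{eq:D} follows in each case.
\end{proof}

\subsection{Aimed paths}

From now on we write
\[
\varrho=\mu^{2/5},\qquad\kappa=\mu^{-1}\,\Delta\wedge\dot\Delta.
\]

\begin{definition}
Fix a large constant $C_0$, independent of $\mu$. An \emph{entry state} is a state with $\Delta\cdot\dot\Delta<0$ and $|\dot X_2|\le C_0$, such that $|X_2|$, $|\dot\Delta|$ and $|\Delta|/\varrho$ lie in $[1/C_0,C_0]$. A continuous path of entry states is \emph{aimed} if $\kappa$ takes both values $\pm\mu^{-1/4}$ on it. A path \emph{leads to} another one if the flow carries it onto the latter, without collisions, in a positive time that depends continuously on the point.
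\end{definition}

\begin{proposition}\label{prop:aim}
For small $\mu$ and every $z\in K$, the ball with center $z$ and radius $\mu^{1/2}|\log\mu|^2$ contains a path, along which the data of planet 2 are those of $z$, that leads to an aimed path in time $o(\mu^{-1/2})$. The aimed path is $o(1)$-close to one of the two states in which both planets sit at a crossing point of the osculating ellipses of $z$.
\end{proposition}

\begin{proof}
Set $\alpha=\mu^{1/2}|\log\mu|^{3/4}$ and $\beta=\mu^{1/2}|\log\mu|^{2/3}$. Then
\[
\mu|\log\mu|/\alpha=o(\beta),\qquad\beta=o(\alpha),\qquad\alpha=o(\varrho),\qquad\varrho^2=o(\beta).
\]
Apply Lemma \ref{lem:shot}, with $T$ to be fixed below, and put $\omega_*=\omega(I_*)$. For $|\nu|\le\beta$, start at $\lambda_*$, with $a_1$ changed so that $\omega=\omega_*+\nu$. These initial conditions lie in the required ball. Along their solutions define
\[
s=\int_0^tn_1,\qquad y=\int_0^t(n_2-\omega_*n_1),\qquad\chi=\mu\int_0^t|\Delta|^{-2}.
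\]
By \eqref{eq:pert},
\begin{equation}\label{eq:track}
I=I_*+O(|\nu|+\chi),\qquad\lambda=\lambda_*+(s,\omega_*s+y)+O(\chi),\qquad\frac{dy}{ds}=\nu+O(\chi),
\end{equation}
with constants independent of $T$.

\medskip\noindent\textbf{Step 1. The total impulse.}
As long as $s\le N-\varrho$, $|y|\le2\beta w(s)$ and $\chi\le\beta$, formulas \eqref{eq:dist}, \eqref{eq:D} and \eqref{eq:track} give $|\Delta|\ge cD(s)$. On an $s$-interval of length at most one, the line comes near only boundedly many punctures. So the integral of $D^{-2}$ over such an interval is at most $C/\min D$. Summing over these intervals and using \eqref{eq:D},
\[
\chi\le C\mu\sum_{1\le j\le N+1}\frac1{\alpha j}\le\frac{C\mu|\log\mu|}\alpha=o(\beta).
\]
Hence the condition $\chi\le\beta$ is never the first to fail, and $dy/ds=\nu+o(\beta)$. In particular $|dy/ds|\le1.1\beta$, so $|y|<2\beta(1+s)$.

\medskip\noindent\textbf{Step 2. Shooting.}
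Stop each solution at the first time when $s=N-\varrho$ or $|y|=2\beta(1+N-s)$. Step 1 applies up to that time. Both $s$ and $|y|-2\beta(1+N-s)$ increase at a positive rate, so the stopping time is continuous in $\nu$.

For $\nu=\pm\beta$ we have $\pm y\ge0.9\beta s$, and the final value satisfies $\pm y>2\beta$. So there is an interval of parameters on which the final value of $y$ stays in $[-2\beta,2\beta]$ and takes both extreme values. On this interval the solutions stop at $s=N-\varrho$. Since $y=(\nu+o(\beta))(N-\varrho)$, we have $|\nu|\le3\beta/T$ there.

\medskip\noindent\textbf{Step 3. The final states.}
By \eqref{eq:track}, the position relative to the target puncture is
\[
\xi:=\lambda-P^*(I)=-\varrho\,(1,\omega_*)+(0,y)+O(\beta/T).
\]
Let $V_1,V_2$ be the velocities on the ellipses $I$ at the corresponding crossing point. Then
\[
\Delta=\frac{\xi_1}{n_1}V_1-\frac{\xi_2}{n_2}V_2+O(\varrho^2),\qquad\dot\Delta=V_1-V_2+O(\varrho).
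\]
In particular $\Delta=-\varrho(V_1-V_2)/n_1+o(\varrho)$, so these are entry states. Moreover
\[
\Delta\wedge\dot\Delta=\frac{V_1\wedge V_2}{n_2}\big(\xi_2-\omega(I)\xi_1\big)+O(\varrho^2)=\frac{V_1\wedge V_2}{n_2}\big(y+O(\beta/T)\big).
\]
Fix $T$ so large that the last error term is at most $\beta$. By transversality, $V_1\wedge V_2$ is bounded away from zero. Hence $\kappa$ takes values of both signs with modulus at least $c\beta/\mu>\mu^{-1/4}$.
\end{proof}

\section{Local analysis close to collision}\label{sec:flyby}

Let $V=m_1\dot X_1+m_2\dot X_2$. While the planets are close to each other and away from the Sun, \eqref{eq:3bp} gives
\begin{equation}\label{eq:rel}
\ddot\Delta=-\mu\frac{\Delta}{|\Delta|^3}+O(|\Delta|),\qquad\dot V=O(1).
\end{equation}

\begin{lemma}\label{lem:flyby}
Fix $\kappa_0\ge1$. Consider an entry state with $|\kappa|\le\kappa_0$, and put $X=X_2$, $u=\dot\Delta$ and
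\begin{equation}\label{eq:ruth}
u'=\frac{i\kappa|u|-1}{i\kappa|u|+1}\,u.
\end{equation}
For small $\mu$, exactly one of the following happens within time $O(\varrho)$.
\begin{enumerate}
\item The planets collide. This requires $\kappa=o(1)$.
\item The distance $|\Delta|$ returns to its initial value, at a time that depends continuously on the state, and at that time $\dot\Delta=u'+o(1)$. Afterwards the solution is $o(1)$-close to the Kepler motion in which both planets start at $X$ with velocities $V+m_2u'$ and $V-m_1u'$. This holds, locally uniformly in $(X,V,u')$, on any bounded time interval on which that Kepler motion has no further collision.
\end{enumerate}
Moreover, every aimed path contains a state of the first kind.
\end{lemma}

\begin{proof}
Let $E_{\rm rel}=\frac12|\dot\Delta|^2-\mu/|\Delta|$, which initially equals $\frac12|u|^2+o(1)$. As long as $t\le c$, $|\Delta|\le|\Delta(0)|$ and $|u|^2/4\le E_{\rm rel}\le|u|^2$, we have
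\[
\frac d{dt}(\Delta\cdot\dot\Delta)=\frac12|\dot\Delta|^2+E_{\rm rel}+O(\varrho^2)\ge c\,(1+|\dot\Delta|^2),\qquad|\Delta\cdot\dot\Delta|\le C\varrho.
\]
Therefore $\int(1+|\dot\Delta|^2)\,dt=O(\varrho)$.

The quantities $E_{\rm rel}$, $\kappa$ and $\Gamma=\Delta/|\Delta|+i\kappa\dot\Delta$ are first integrals of \eqref{eq:rel} without its remainder. With the remainder,
\[
\dot E_{\rm rel}=O(\varrho|\dot\Delta|),\qquad\dot\kappa=O(\varrho^2/\mu),\qquad\dot\Gamma=O\big(|\dot\kappa||\dot\Delta|+|\kappa|\varrho\big).
\]
Since $\varrho^3/\mu=\mu^{1/5}$, all three vary by $o(1)$. So this stage lasts a time $O(\varrho)$, and it ends either at a collision or at a transversal return of $|\Delta|$ to its initial value. At a collision $|\Delta\wedge\dot\Delta|\le|\Delta||\dot\Delta|\to0$, so the initial value of $\kappa$ was $o(1)$.

In the second case, the final speed $|\dot\Delta|$ is $|u|+o(1)$. Since $\Delta\wedge\dot\Delta=o(\varrho)$, the vector $\Delta/|\Delta|$ equals $-\dot\Delta/|\dot\Delta|+o(1)$ at entry and $\dot\Delta/|\dot\Delta|+o(1)$ at exit. Comparing the two values of $\Gamma$ gives $\dot\Delta=u'+o(1)$ at exit. By \eqref{eq:rel}, $X_2$ and $V$ have changed by $o(1)$.

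Count time from the exit. While $|\dot\Delta-u'|\le|u'|/2$ we have $|\Delta|\ge c(\varrho+t)$, so the time integral of the mutual attraction is $O(\mu/\varrho)=o(1)$. Hence this condition persists for a short time independent of $\mu$, and Gronwall's inequality gives the comparison with the Kepler motion during that time. From then on the comparison follows from continuous dependence.

Finally, an aimed path has a subpath on which $|\kappa|\le1$ and $\kappa$ runs from $-1$ to $1$. Suppose that it contains no state of the first kind. Then along each of its solutions $|\Delta|^2$ has a unique and non-degenerate minimum during the encounter. At this minimum $\Delta$ and $\dot\Delta$ are non-zero and orthogonal. So the value of $\kappa$ at the minimum is a continuous function on the subpath that never vanishes. It equals $-1+o(1)$ at one end and $1+o(1)$ at the other, which is a contradiction.
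\end{proof}

\section{Proof of Theorems \ref{thm:dense} and \ref{thm:final}}\label{sec:proofdense}

\subsection{Collisions and ejections}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Item 1 follows from Proposition \ref{prop:aim} and the last statement of Lemma \ref{lem:flyby}.

For item 2, by compactness it is enough to treat the states $z$ near a given $z_0\in\mathcal E$. Let $X$ be one of the crossing points of $z_0$, and let $u=V_1-V_2$ there. For $|u'|=v$ put $V_1'=V+m_2u'$ and $V_2'=V-m_1u'$, so that $V_1'\wedge V_2'=u'\wedge V$. At $u'=vV/|V|$, conditions \eqref{eq:E} say that $|V_1'|>\sqrt{2/|X|}$ and $X\wedge V_2'\ne0$. Also, $u'\wedge V$ changes sign at this value. So we can choose a nearby $u'\ne\pm u$ such that
\[
|V_1'|>\sqrt{2/|X|},\qquad(V_1'\wedge V_2')\,(X\wedge V_2')>0.
\]

Consider the Kepler motion that starts at $X$ with velocities $V_1',V_2'$. Planet 1 has positive energy. The sum of the Kepler energies weighted by $m_1,m_2$ is the same as for $z_0$, hence negative. So planet 2 describes a non-degenerate ellipse. By the sign condition, planet 1 leaves the interior of this ellipse transversally at $X$. It never meets the ellipse again. Indeed, either it moves radially outwards, or it moves on a hyperbola, which comes from infinity and so has already met the ellipse once before $X$. Therefore Lemma \ref{lem:escape} applies to the state of this Kepler motion at time $1$.

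Since $u'\ne\pm u$, it is given by \eqref{eq:ruth} for a real $\kappa_X\ne0$. Let $z$ be close to $z_0$ and $\mu$ small. The aimed path of Proposition \ref{prop:aim} lies near one of the two crossing points $X$, and it contains a state with $\kappa=\kappa_X$. By Lemma \ref{lem:flyby}, this solution enters the neighborhood given by Lemma \ref{lem:escape} without colliding. So do all nearby solutions.
\end{proof}

\begin{proof}[Proof of item 1 of Theorem \ref{thm:final}]
Take a box in $\Psi_0^{-1}(\mathcal U)$ as in Section \ref{sec:proofstable}. By Lemma \ref{lem:count}, there are a good fraction $p/q$ with $q\ge q_0$ and an admissible $g_0$ such that $(h,g_0,G_0)$ is interior to $J_h\times J_g\times J_G$. Keep them fixed and let $\mu\to0$. Then $\eps\to0$ and $\sigma\asymp\mu^{1/2}$. The center $(g_0,G_0)$ depends smoothly on $h$, so the union of the ellipses \eqref{eq:ellipse} over nearby $h$ contains a ball of radius $c\mu^{1/2}$. Since $\Psi_\mu\to\Psi_0$ in $C^1$, the claim follows from Proposition \ref{prop:island}.
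\end{proof}

\subsection{Final motions}

We return to the RPC3BP. Let $K$ be as in item 2 of Theorem \ref{thm:final}, $z\in K$ and $h=H_0(z)$. On $\mathcal V$ we have $H_0<|G|<\sqrt2$, so $|h|\le\sqrt2-c$. On the aimed path of Proposition \ref{prop:aim} we have $H_\mu=h+o(1)$. All the paths below are obtained from this one by restriction and by the flow. Since $H_\mu$ is conserved, they satisfy the same estimate.

A Kepler orbit with $H_0=h$ and small Kepler energy $E$ has angular momentum $E-h$. If it meets Jupiter, its relative velocity in the rotating frame is
\[
u^\pm(E)=\pm\sqrt{2+2E-(E-h)^2}+i(E-h-1),
\]
where the sign $+$ corresponds to outward motion. We fix a small $\eta>0$, depending only on $K$, and then take $\mu$ small. Put $u_k^\pm=u^\pm(-k\eta)$ for $k=0,1,2,3$.

We say that an aimed path \emph{has velocity $u$} if $|\dot\Delta/X_2-u|\le\eta^{3/2}$ along it. We say that $k$ is \emph{allowed} for $u$ if $|u-u_k^+|\ge\eta/2$ and $|u+u_k^+|\ge\eta/2$.

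\begin{lemma}\label{lem:return}
Consider an aimed path with velocity $u$, and let $k$ be allowed for $u$.
\begin{enumerate}
\item If $k\ge1$, a subpath leads to an aimed path with velocity $u_k^-$, and $|X_1|\le2/\eta$ on the way.
\item If $k=0$, the path meets $\mathcal H^+$ and $\mathcal P^+$. Moreover, for every $R$, a subpath leads to an aimed path with velocity $u_0^-$, and each of its solutions reaches $|X_1|>R$ on the way.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. Departure.}
Let $J_k=[-k\eta-\eta^2,-k\eta+\eta^2]$. The arc $u^+(J_k)$ stays at distance at least $\eta/4$ from the vectors $\pm\dot\Delta/X_2$ of the path. As $\kappa$ runs over $(0,\infty)$ or over $(-\infty,0)$, the factor in \eqref{eq:ruth} runs over the upper or the lower open half of the unit circle.

Take $\kappa_0=\kappa_0(\eta)$ large, and restrict to a subpath on which $\kappa$, with the appropriate sign, runs through $1/\kappa_0\le|\kappa|\le\kappa_0$. By Lemma \ref{lem:flyby}, its solutions do not collide during the encounter. On a smaller subpath, the outgoing velocity stays $o(1)$-close to $u^+(J_k)$ and goes from one end of this arc to the other.

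Let $Y=X_1-\mu X_2$ be the barycentric position, and put $r=|Y|$, $\Theta=Y\wedge\dot Y$ and $E=\frac12|\dot Y|^2-1/r$. By Lemma \ref{lem:flyby}, these solutions move outwards and cross $r=4$ transversally. There $E$ runs through $J_k$ up to $o(1)$, and $\Theta=-h+O(\eta)$.

\medskip\noindent\textbf{Step 2. The excursion.}
For $r\ge4$ we have $\ddot Y=-Y/r^3+O(\mu r^{-4})$. While $r\ge4$, $\Theta^2\le2$ and $E\le1/4$, this gives
\[
-2r^{-2}\le\ddot r\le-\tfrac13r^{-2},\qquad|\dot r|\le1,\qquad\text{hence}\qquad\int r^{-2}\,dt\le6.
\]
So $E$ and $\Theta$ vary by $O(\mu)$ and $\arg Y$ varies by at most $9$, however long the excursion lasts. In particular the assumptions on $E$ and $\Theta$ persist.

Since $\dot r$ decreases, each solution either returns transversally to $r=4$, or is hyperbolic, or is parabolic. Returning is an open condition. So is being hyperbolic, because $\frac12\dot r^2-2/r$ does not decrease while $\dot r>0$.

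If $k\ge1$, all the solutions return and satisfy $|X_1|\le2/\eta$. For small $\mu$ the return time is $2\pi(-2E)^{-3/2}+O(1)$, with a constant independent of $\eta$. It therefore varies by at least $c\eta^{-1/2}$ along the path.

If $k=0$, one end of the path returns and the other is hyperbolic. Starting from the former, the first solution that does not return is not hyperbolic, so it is parabolic. As the parameter approaches this solution, the return time and the maximum of $r$ tend to infinity.

In both cases we obtain a compact subpath of returning solutions, which reach $|X_1|>R$ if $k=0$, along which the final value of the angle $\arg Y-t$ varies by at least $c\eta^{-1/2}$. Here we use that this angle varies by $O(1)$ along the path at the outward crossing of $r=4$.

\medskip\noindent\textbf{Step 3. Return to Jupiter.}
Consider the osculating Kepler motion at the return to $r=4$. It first reaches the unit circle at some time $t_1$, at a point $e^{i(t_1+\psi)}$. The continuous angle $\psi$ differs from the final value of $\arg Y-t$ by an amount bounded independently of $\eta$. So, for small $\eta$, there is a subpath on which $\psi$ runs through $[-\sqrt\mu,\sqrt\mu]$, after subtracting a multiple of $2\pi$.

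The Kepler motion satisfies $|X_1|-1\ge c(t_1-t)$. Hence, up to the time $t_1-\varrho$, the true solution differs from it by $O(\mu/\varrho)=O(\mu^{3/5})$. At that time,
\[
e^{-it_1}\Delta=-\varrho\,\tilde u+i\psi+O(\mu^{3/5}),\qquad e^{-it_1}\dot\Delta=\tilde u+O(\varrho),
\]
where $e^{it_1}\tilde u$ is the Kepler relative velocity at time $t_1$, and $\tilde u=u_k^-+O(\eta^2)$. These are entry states, and
\[
\Delta\wedge\dot\Delta=-\psi\re\tilde u+O(\mu^{3/5}).
\]
Since $|\re\tilde u|\ge c$, they form an aimed path with velocity $u_k^-$.
\end{proof}

\begin{proof}[Proof of item 2 of Theorem \ref{thm:final}]
The vectors $u_k^+$ are at least $\eta$ apart, and their real parts are at least $c$. The same holds for the vectors $-u_k^-$. So, for a given $u$, at most one $k$ is not allowed. Likewise, $0$ fails to be allowed for at most one of $u_1^-,u_2^-,u_3^-$. Therefore, for every $u$ there is $k\in\{1,2,3\}$ such that $k$ is allowed for $u$ and $0$ is allowed for $u_k^-$. In other words, we can always apply item 1 of Lemma \ref{lem:return} in such a way that item 2 can be applied next.

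Start from the path of Proposition \ref{prop:aim}, along which $\dot\Delta/X_2$ is constant up to $o(1)$. Applying item 1 and then item 2 gives points of $\mathcal H^+$ and $\mathcal P^+$.

An infinite sequence of applications of the lemma gives nested compact intervals of initial conditions. Each stage takes a time bounded below and contains no collision, so a point in their intersection has a solution defined for all $t\ge0$. If we use only item 1, this solution belongs to $\mathcal B^+$. If we alternate items 1 and 2 with $R\to\infty$, it belongs to $\mathcal{OS}^+$.
\end{proof}

\appendix

\section{Proof of Lemmas \ref{lem:map} and \ref{lem:cot}}\label{app:map}

\begin{proof}[Proof of Lemma \ref{lem:map}]
Put $\delta(\ell)=d+\min_\pm|\ell-\ell_\pm(G_*)|$. By \eqref{eq:quad} and compactness, $|Z_0(\ell;g_*,G_*)-1|\ge c\,\delta(\ell)$. Moreover
\begin{equation}\label{eq:deltaint}
\int_0^{2\pi}\delta(\ell)^{-m}\,d\ell\le Cd^{1-m},\qquad m=2,3,4.
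\end{equation}
The Cartesian components of $Z$ are real-analytic in the Delaunay variables. So, for real $\ell$, the function $W$ extends holomorphically in $(g,L,G)$ to the ball of radius $c\,\delta(\ell)$ around the Kepler orbit of $(g_*,G_*)$. Its derivatives of order $m$ are $O(\delta^{-1-m})$ there. With \eqref{eq:deltaint}, this already gives $\partial_G\partial_gM=O(d^{-2})$.

The equation $H_\mu=h$ reads $L=(-2(h+G+\mu W))^{-1/2}$. By hypothesis $\mu\delta^{-2}$ is small. The contraction principle therefore gives, on a smaller ball, a holomorphic solution
\[
L=\Lambda(\ell,g,G)=L_0(G)+\mu\,\omega(G)\,W_0+O(\mu^2\delta^{-3}),\qquad W_0=W|_{L=L_0(G)}.
\]
On real orbits $\dot\ell=L^{-3}+O(\mu\delta^{-2})>0$, so we can use $\ell$ as time. The reduced equations are Hamiltonian, and by Cauchy's estimates they take the form
\[
\frac{dg}{d\ell}=-\partial_G\Lambda=-\omega(G)+O(\mu\delta^{-2}),\qquad\frac{dG}{d\ell}=\partial_g\Lambda=\mu\,\omega\,\partial_gW_0+O(\mu^2\delta^{-4}).
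\]

By \eqref{eq:deltaint}, a solution stays within $O(\mu/d)$ of the Kepler solution with the same data, for as long as it remains in the above balls. Since $\mu/d$ is a small multiple of $d$, solutions that start in a polydisc of radius $cd$, with $c$ small, remain there for $0\le\ell\le2\pi$. This proves that $F$ is holomorphic and preserves area. It also gives the first component of $F$ and the last statement of the lemma.

Finally, evaluating $\mu\omega\,\partial_gW_0$ on the Kepler solution instead of the true one produces an error $O(\mu^2d^{-1}\delta^{-3})$. Integrating with \eqref{eq:deltaint} gives the second component of $F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cot}]
Fix a small $\tau_0>0$. The only contributions to $M$ that are not uniformly analytic in $g$ are the two integrals $\int_{-\tau_0}^{\tau_0}|Z_0-1|^{-1}d\tau$, one for each crossing, when the corresponding $\gamma=g-g_\pm$ is small. An elementary integration gives
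\[
\int_{-\tau_0}^{\tau_0}\mathcal N(\tau,\gamma)^{-1/2}\,d\tau=-\frac2v\log|\gamma|+(\text{a function analytic at }\gamma=0).
\]

By \eqref{eq:quad}, the difference $|Z_0-1|^{-1}-\mathcal N^{-1/2}$ is bounded. Around a real point $(\tau,\gamma)\neq(0,0)$, it extends to a bounded holomorphic function of $\gamma$ on a disc of radius $c(|\tau|+|\gamma|)$. Its $\gamma$-derivative is thus $O((|\tau|+|\gamma|)^{-1})$. So the $\tau$-integral of this difference has derivative $O(|\log|\gamma||)$, and it is continuous at $\gamma=0$ by dominated convergence.

It follows that
\[
M+\frac2v\sum_\pm\log\Big|\sin\frac{g-g_\pm}2\Big|
\]
is continuous on $\T$, and that its derivative $B$ is $O(1+|\log d|)$ on the discs of the statement. In particular $B$ is integrable with zero mean, and $|B|\le Cd^{-3/4}$. The bound for $\partial_gB$ follows from Cauchy's estimate after halving $c$.
\end{proof}

\section{Proof of Lemmas \ref{lem:count} and \ref{lem:sums}}\label{app:arith}

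\begin{proof}[Proof of Lemma \ref{lem:count}]
By M\"obius inversion, the number of reduced fractions in $J$ with $Q\le q\le2Q$ is $9\pi^{-2}|J|Q^2+O(Q\log Q)$.

Suppose that $p/q$ is not good. Then $k\bar p\equiv\pm j\pmod q$ for some $1\le k<q$ and $j\ge1$ with $jk^2<q/100$. So there is an integer $r$ with
\[
jp-rq=\pm k,\qquad jk^2<Q/50.
\]
Dividing by $\gcd(j,r)$, we may assume that $j$ and $r$ are coprime.

Fix $j\le Q/50$. Since $|r/j-p/q|<1/j$, there are at most $j|J|+3$ choices of $r$. There are at most $2\sqrt{Q/(50j)}$ choices of $\pm k$. These data determine $q$ modulo $j$, which leaves at most $2Q/j$ choices of $q$, and then they determine $p$. So the number of fractions that are not good is at most
\[
\frac{4Q^{3/2}}{\sqrt{50}}\sum_{j\le Q/50}\frac{j|J|+3}{j^{3/2}}\le\frac4{25}|J|Q^2+AQ^{3/2}.
\]
Since $9/\pi^2-4/25>1/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sums}]
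The points $g_j$ are the points $g_0+2\pi k/q$, with $j\equiv-k\bar p\pmod q$. So $0\le j<n$ exactly when $-k\bar p/q$ lies in $[0,n/q)$ modulo $1$. Let $\chi_k$ be the indicator of this event minus $n/q$. The quantity to be estimated is $\sum_k\chi_k\,\phi(g_0+2\pi k/q)$.

We apply the Erd\H os--Tur\'an inequality \cite[Chapter 2, Theorem 2.5]{KN} to the rotation by $-\bar p/q$. It bounds the sum of $\chi_k$ over any $m\le q$ consecutive values of $k$ by
\[
A\Big(\frac mH+\sum_{l=1}^H\frac1{l\,\|l\bar p/q\|}\Big),\qquad1\le H<q.
\]
Since $p/q$ is good, this is at most $A(m/H+H^2)$. The choice $H=\lfloor m^{1/3}\rfloor$ gives the bound $Am^{2/3}$.

Cut $\T$ at the two given points and at the midpoints between them. On each of the resulting arcs, of which there are at most four, number the points $g_0+2\pi k/q$ starting from the singular end. The $m$-th point has $d\ge m/q$. So $|\phi|\le q^\theta m^{-\theta}$ there, and $\phi$ changes by at most $2\pi q^\theta m^{-1-\theta}$ up to the next point. Summation by parts bounds the contribution of the arc by
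\[
Aq^\theta\Big(1+\sum_{m\ge1}m^{2/3-1-\theta}\Big).
\]
The series converges because $\theta>2/3$.
\end{proof}

\end{document}
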